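\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
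\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title{The dimension of bounded Cartan orbits for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hausdorff dimension of the set of points with bounded Cartan orbit in the quotients of the split symplectic and orthogonal groups by their integer points. For $\Sp_{2m}(\RR)/\Sp_{2m}(\ZZ)$ it equals $3m$. This is the value given by the algebraic examples, although Margulis' orbit closure conjecture fails for bounded orbits in this space.

We also treat special linear groups over division algebras, nondense orbits in two families of compact quotients, and a Littlewood-type problem for symmetric matrices. The main tool is an inequality which bounds the dimension of a compact invariant set by an average of topological entropies.
\end{abstract}

\maketitle

\section{Introduction}

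\subsection{Bounded orbits of Cartan actions}

Let $G$ be a connected simple Lie group with finite center which is split over $\RR$, let $\Gamma$ be a lattice in $G$, and put $X=G/\Gamma$. Fix a split Cartan subalgebra $\fa$ of $\fg=\mathrm{Lie}(G)$, with root system $\Phi$, and let $A=\exp\fa$. For a subgroup $F\subseteq A$ consider the sets
$$
B(F):=\{x\in X:\overline{Fx}\text{ is compact}\},\qquad
ND(F):=\{x\in X:\overline{Fx}\neq X\}.
$$
Throughout, $\dim$ denotes Hausdorff dimension. If $F$ is a one-parameter group, then $B(F)$ has full dimension \cite{Da86,KM96}. For $F=A$ of rank at least two the situation is very different. Einsiedler, Katok and Lindenstrauss \cite[Theorem 10.2]{EKL06} proved that
\begin{equation}\label{eq:ekl}
\dim B(A)=n-1\qquad\text{for }X=\SL_n(\RR)/\SL_n(\ZZ),\ n\ge3.
\end{equation}
This is the dimension form of the conjecture, going back to Cassels and Swinnerton-Dyer \cite{CSD55}, that every bounded $A$-orbit in this space is compact.

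\smallskip
It is natural to ask for the analogue of \eqref{eq:ekl} for other groups. Here there are more bounded orbits. For example, $\Sp_{2m}(\RR)/\Sp_{2m}(\ZZ)$ contains a product of $m$ copies of $\SL_2(\RR)/\SL_2(\ZZ)$, and products of bounded geodesics form a subset of $B(A)$ of dimension $3m$. Margulis \cite{Ma00} conjectured that orbit closures are homogeneous in the absence of such rank one factors, which suggests that the largest families of bounded orbits are of this algebraic kind. However, unbounded counterexamples to the conjecture were found in \cite{Mau10,Shp11}, and Wang and Wei \cite{WW26} have recently found bounded ones. For each $m\ge2$ they construct a point of $\Sp_{2m}(\RR)/\Sp_{2m}(\ZZ)$ with bounded $A$-orbit such that $\overline{Ax}\smallsetminus Ax$ is not covered by countably many orbits of proper closed subgroups. So the dimension of $B(A)$ cannot be read off from the conjectured classification.

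Nor does it follow directly from the classification of measures of positive entropy in \cite{EK03,EL15}. The proof of \eqref{eq:ekl} shows that compact invariant sets have zero entropy, and zero entropy gives zero dimension transversally to $A$. In the presence of rank one factors the entropy is positive, and one needs a comparison between entropy and dimension which loses nothing. The comparisons in \cite[Proposition 2.4]{BET15} and \cite[Lemma 3.1]{KW25} involve a single element of $A$ and are designed for sets of nearly full dimension. For $\Sp_{2m}$ they give at best a bound of order $m^2$.

\smallskip
Our first result answers the question for the remaining split classical groups. Write $\SO_{m,m}$ and $\SO_{m+1,m}$ for the special orthogonal groups of the forms $\sum_{i=1}^m x_iy_i$ and $\sum_{i=1}^m x_iy_i+z^2$.

\begin{theorem}\label{T:split}
Let $\bG$ be one of the groups below, $G=\bG(\RR)^\circ$ and $\Gamma=G\cap\bG(\ZZ)$. Then
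$$
\dim B(A)=\begin{cases}
3m&\text{if }\bG=\Sp_{2m}\text{ or }\SO_{m+1,m},\ m\ge2,\\
3m&\text{if }\bG=\SO_{m,m},\ m\ge4\text{ even},\\
3m-2&\text{if }\bG=\SO_{m,m},\ m\ge5\text{ odd}.
\end{cases}
$$
\end{theorem}

The group $\SO_{3,3}$ is isogenous to $\SL_4$ and is covered by \eqref{eq:ekl}. The method also applies to other lattices. On compact quotients it gives the exact dimension of the set of nondense orbits.

\begin{theorem}\label{T:forms}
Let $D$ be a central division algebra over $\QQ$ of degree $d\ge2$ with $D\otimes\RR\cong M_d(\RR)$, and let $\mathcal O$ be an order in $D$.
\begin{enumerate}
\item[\rm(1)] If $k\ge2$ and $X=\SL_{kd}(\RR)/\SL_k(\mathcal O)$, then $\dim B(A)=kd^2-1$.
\item[\rm(2)] If $d$ is composite with least prime factor $p$, and $X=\SL_d(\RR)/\SL_1(\mathcal O)$, then $\dim ND(A)=d^2/p-1$.
\item[\rm(3)] If $m\ge2$ and $X$ is the quotient of $\SO_{m+1,m}(\RR)^\circ$ by any cocompact lattice, then $\dim ND(A)=2m^2-m$.
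\end{enumerate}
\end{theorem}

To our knowledge none of these values was known before. All the upper bounds come from the following inequality, in which $t^+=\max(t,0)$.

\begin{theorem}\label{T:ineq}
Let $Y\subseteq X$ be compact and $A$-invariant. Let $V\subset\fa$ be finite, and let $\lambda_v\ge0$ $(v\in V)$ satisfy $\sum_{v\in V}\lambda_v\,\alpha(v)^+\ge1$ for every $\alpha\in\Phi$. Then
$$
\dim Y\le\dim A+\sum_{v\in V}\lambda_v\,\htop(\exp v|_Y).
$$
\end{theorem}

One may think of a point of $Y$ as having one string of digits for each root. An orbit segment of $\exp v$ of length $n$ determines the first $n\alpha(v)^+$ digits of the string for $\alpha$. The hypothesis says that the segments read every string at average speed at least one. Thus the theorem is a dynamical version of Shearer's entropy inequality \cite{CGFS86}. Since $G$ is not abelian, the digits make sense only locally, and we work scale by scale as in the method of local entropy averages of Hochman and Shmerkin \cite{HS12}. Different roots are read at different speeds, and a logarithmic average over the scales compensates for this.

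\begin{remark}
We do not treat the exceptional groups or arbitrary lattices, because Theorem \ref{T:ineq} need not match the algebraic examples there. For instance, in Rees' compact quotient of $\SL_3(\RR)$ (see \cite{LW01}) our argument gives only $4\le\dim ND(A)\le5$.
\end{remark}

\subsection{An application to symmetric systems of linear forms}

Let $\|\cdot\|$ be the distance to the nearest integer. For a real symmetric $m\times m$ matrix $S$ put
$$
c(S):=\inf_{q\in\ZZ^m\smallsetminus\{0\}}\ \max_{1\le i\le m}\ \max(1,|q_i|)\cdot\|(Sq)_i\|.
$$
For $m=1$ the condition $c(S)>0$ defines the badly approximable numbers. In general it says that $S$ is badly approximable uniformly over all symplectic choices of weights. Such matrices are the symplectic counterpart of the exceptions to Littlewood's conjecture, which have dimension zero by \cite{EKL06}.

\begin{corollary}\label{C:sym}
For every $m\ge2$, the set of real symmetric $m\times m$ matrices $S$ with $c(S)>0$ has Hausdorff dimension exactly $m$.
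\end{corollary}

\subsection{The structure of the paper}

Section \ref{S:count} proves a more general form of Theorem \ref{T:ineq}. In Section \ref{S:rigid} we bound the entropies on its right-hand side by the high entropy method and deduce Theorems \ref{T:split} and \ref{T:forms}. The arithmetic input for this is Lemma \ref{L:arith}, which is proved in Appendix \ref{A:a}. Corollary \ref{C:sym} is proved in Section \ref{S:cone}.

\section{Counting Arguments: Proof of Theorem \ref{T:ineq}}\label{S:count}

\subsection{Bowen balls}

Fix a right-invariant Riemannian metric on $G$, and denote by $d$ both its distance function and the induced one on $X$. Fix a nonzero vector $E_\alpha$ in each root space $\fg_\alpha$. For $\xi\in\fg$ let $\xi_\alpha$ be the coefficient of $E_\alpha$ in the root space decomposition of $\xi$. The following lemma is standard.

\begin{lemma}\label{L:bowen}
Let $Y\subseteq X$ be compact, and let $a=\exp v$, $v\in\fa$, satisfy $aY\subseteq Y$. There are $\eta,C>0$ with the following property. If $y\in Y$, $d(g,1)\le\eta$ and $d(a^igy,a^iy)\le\eta$ for $0\le i\le n$, then
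$$
|(\log g)_\alpha|\le Ce^{-n\alpha(v)}\qquad\text{for all }\alpha\in\Phi.
$$
\end{lemma}

\begin{proof}
Choose a neighborhood $\Omega$ of $0$ in $\fg$ such that, for all $y\in Y$, the map $\exp$ is injective on $\Omega$ and $h\mapsto hy$ is isometric on $\exp\Omega$. Take $\eta$ so small that $\log h$ and $\Ad(a)\log h$ lie in $\Omega$ whenever $d(h,1)\le\eta$.

Put $g_i=a^iga^{-i}$. If $i<n$ and $d(g_i,1)\le\eta$, then $\log g_{i+1}=\Ad(a)\log g_i\in\Omega$, and hence $d(g_{i+1},1)=d(a^{i+1}gy,a^{i+1}y)\le\eta$. By induction $\Ad(a^n)\log g\in\Omega$.
\end{proof}

\subsection{A generalization of Theorem \ref{T:ineq}}

Theorem \ref{T:ineq} is the case $U=G$ of the next statement.

\begin{proposition}\label{P:ineq}
Let $U\subseteq G$ be a closed connected subgroup with Lie algebra $\fu=\fu_0\oplus\bigoplus_{\alpha\in\Delta}\fg_\alpha$, where $\fu_0\subseteq\fa$ and $\Delta\subseteq\Phi$. Let $V\subset\fa$ be finite, and let $\lambda_v\ge0$ satisfy
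\begin{equation}\label{eq:weights}
\sum_{v\in V}\lambda_v\,\alpha(v)^+\ge1\qquad\text{for all }\alpha\in\Delta.
\end{equation}
Let $Y\subseteq X$ be compact, with $\exp(v)Y\subseteq Y$ for all $v\in V$. Then for every $x\in X$,
$$
\dim\{u\in U:ux\in Y\}\le\dim\fu_0+\sum_{v\in V}\lambda_v\,\htop(\exp v|_Y).
$$
\end{proposition}

\begin{proof}
We may assume that the left-hand side is positive. Let $s>0$ be smaller than it. Fix $\eta$ for which Lemma \ref{L:bowen} holds for all $v\in V$, and a small ball $\Omega\subset\fu$ around $0$ such that $d(\exp\xi'\exp(-\xi),1)\le\eta$ for $\xi,\xi'\in\Omega$. Replace $x$ by a suitable point of $Ux$. By Frostman's lemma there is then a probability measure $\nu$ with compact support
$$
Z\subseteq\{\xi\in\Omega:\exp(\xi)x\in Y\}
$$
which gives mass at most $C_\nu r^s$ to every ball of radius $r$. All Shannon entropies below are taken with respect to $\nu$.

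Fix a large integer $b$ and put $\ell=\log b$. The constants in $O(\cdot)$ will not depend on $b$ or on the indices $k,n$ below. The terms $o(\cdot)$ may depend on $b$ and $\nu$.

\smallskip
\emph{Local digits.} For $k\ge1$ let $\cP_k$ be the partition of $Z$ induced by the $b$-adic cubes of side $b^{-k}$ in $\fu$. Choose a point $\zeta_P$ in each $P\in\cP_k$ and define
$$
\varphi_k(\xi):=\log\big(\exp\xi\,\exp(-\zeta_P)\big)\in\fu,\qquad\xi\in P.
$$
If $\Omega$ is small enough, $\varphi_k$ is bi-Lipschitz on each $P$ with uniform constants, and $\varphi_k=O(b^{-k})$. For $\xi,\xi'\in P$ we have $\exp\xi'\exp(-\xi)=\exp\varphi_k(\xi')\exp(-\varphi_k(\xi))$. The Campbell--Hausdorff formula therefore gives
\begin{equation}\label{eq:bch}
\log\big(\exp\xi'\exp(-\xi)\big)=\varphi_k(\xi')-\varphi_k(\xi)+O(b^{-2k}).
\end{equation}

For $S\subseteq\Delta$ let $\cQ_{k,S}$ be the refinement of $\cP_k$ according to the values of the integers $\lfloor b^{k+1}\varphi_k(\xi)_\alpha\rfloor$, $\alpha\in S$. Since $\varphi_k$ is Lipschitz, each atom of $\cP_{k+1}$ meets $O(1)$ atoms of $\cQ_{k,S}$. An atom of $\cQ_{k,\Delta}$ is mapped by $\varphi_k$ into a box with $\dim\fu_0$ sides of length $O(b^{-k})$ and all other sides of length $b^{-k-1}$. So it meets $O(b^{\dim\fu_0})$ atoms of $\cP_{k+1}$. Hence
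\begin{equation}\label{eq:compare}
H(\cQ_{k,S}\mid\cP_{k+1})=O(1),\qquad
H(\cP_{k+1}\mid\cQ_{k,\Delta})\le\ell\dim\fu_0+O(1).
\end{equation}

Fix any total order on $\Delta$ and put
$$
\iota_\alpha(k):=H\big(\cQ_{k,\{\alpha\}}\mid\cQ_{k,\{\beta:\beta<\alpha\}}\big),\qquad
F_\alpha(t):=\sum_{k\ge1,\ (k+1)\ell\le t}\iota_\alpha(k).
$$
We have $0\le\iota_\alpha(k)\le\ell+O(1)$, so $F_\alpha$ is nondecreasing and $F_\alpha(t)=O(t)$. By the chain rule, and since conditioning does not increase entropy,
\begin{equation}\label{eq:chain}
\sum_{\alpha\in S}\iota_\alpha(k)\le H(\cQ_{k,S}\mid\cP_k),\qquad\text{with equality for }S=\Delta.
\end{equation}

\smallskip
\emph{A lower bound from the dimension.} By \eqref{eq:compare} and \eqref{eq:chain},
$$
H(\cP_{k+1}\mid\cP_k)\le\sum_{\alpha\in\Delta}\iota_\alpha(k)+\ell\dim\fu_0+O(1).
$$
The Frostman condition gives $H(\cP_N)\ge sN\ell-o(N)$. Summing over $k$, we obtain
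\begin{equation}\label{eq:lower}
\sum_{\alpha\in\Delta}F_\alpha(t)\ge\big(s-\dim\fu_0-O(1/\ell)\big)t-o(t)\qquad(t\to\infty).
\end{equation}

\smallskip
\emph{An upper bound from the entropy.} Fix $v\in V$, and put $a=\exp v$ and $h(v)=\htop(a|_Y)$. We can cover $Y$ by at most $e^{nh(v)+o(n)}$ closed sets of diameter at most $\eta$ in the metric $\max_{0\le i\le n}d(a^i\cdot,a^i\cdot)$. Pulling back by $\xi\mapsto\exp(\xi)x$ and removing overlaps, we get a partition $\cB$ of $Z$ with $H(\cB)\le nh(v)+o(n)$.

For $k\ge1$ let
$$
S_k:=\{\alpha\in\Delta:(k+1)\ell\le n\alpha(v)\},\qquad\cQ:=\cQ_{k,S_k}.
$$
Suppose that $\xi,\xi'$ lie in one atom of $\cB\vee\cP_k$, and that $\alpha\in S_k$. By Lemma \ref{L:bowen} and \eqref{eq:bch},
$$
\varphi_k(\xi')_\alpha-\varphi_k(\xi)_\alpha=O\big(e^{-n\alpha(v)}+b^{-2k}\big)=O(b^{-k-1}).
$$
Thus $H(\cQ\mid\cB\vee\cP_k)=O(1)$. Since $\cQ$ refines $\cP_k$, it follows that
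\begin{align*}
H(\cQ\mid\cP_k)&=H(\cB\mid\cP_k)-H(\cB\mid\cQ)+H(\cQ\mid\cB\vee\cP_k)\\
&\le H(\cB\mid\cP_k)-H(\cB\mid\cP_{k+1})+O(1).
\end{align*}
In the last step we used $H(\cB\mid\cP_{k+1})\le H(\cB\mid\cQ)+H(\cQ\mid\cP_{k+1})$ and \eqref{eq:compare}.

Now apply \eqref{eq:chain} and sum over those $k$ for which $S_k\ne\varnothing$. They form an initial segment of length $O(n/\ell)$, and the right-hand side telescopes to at most $H(\cB)+O(n/\ell)$. This gives
\begin{equation}\label{eq:upper}
\sum_{\alpha\in\Delta}F_\alpha\big(t\,\alpha(v)^+\big)\le\big(h(v)+O(1/\ell)\big)t+o(t)
\end{equation}
for $t=n$. By monotonicity it holds for real $t\to\infty$.

\smallskip
\emph{Averaging over the scales.} Choose $T_j\to\infty$ such that the limits
$$
c_\alpha:=\lim_{j\to\infty}\frac1{\log T_j}\int_1^{T_j}F_\alpha(t)\,\frac{dt}{t^2}\ \ge0
$$
exist for all $\alpha\in\Delta$. Since $F_\alpha(t)=O(t)$, a change of variables shows that the same average of $F_\alpha(\theta t)$ tends to $\theta c_\alpha$ for every $\theta\ge0$. So \eqref{eq:lower} and \eqref{eq:upper} yield
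$$
\sum_{\alpha\in\Delta}c_\alpha\ge s-\dim\fu_0-O(1/\ell),\qquad
\sum_{\alpha\in\Delta}c_\alpha\,\alpha(v)^+\le h(v)+O(1/\ell).
$$
Multiply the second inequality by $\lambda_v$, sum over $v$, and use \eqref{eq:weights}. The result is
$$
s\le\dim\fu_0+\sum_{v\in V}\lambda_vh(v)+O(1/\ell).
$$
Letting $b\to\infty$ finishes the proof.
\end{proof}

\section{Rigidity Arguments: Proof of Theorems \ref{T:split} and \ref{T:forms}}\label{S:rigid}

\subsection{Step 1: Passing to $A$-invariant measures}

The first lemma is the averaging argument used in \cite{EKL06}. We include the short proof.

\begin{lemma}\label{L:average}
Let $\mathcal C\subseteq\fa$ be a closed convex cone with nonempty interior, and let $Y\subseteq X$ be compact with $\exp(\mathcal C)Y\subseteq Y$. Then for every $v\in\mathcal C$,
$$
\htop(\exp v|_Y)\le\sup_\mu h_\mu(\exp v),
$$
where $\mu$ runs over the $A$-invariant and $A$-ergodic probability measures supported in $Y$.
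\end{lemma}

\begin{proof}
Put $a=\exp v$. By Lemma \ref{L:bowen}, the points of $Y$ whose forward orbit stays $\eta$-close to that of $y$ have the form $\exp(\xi)y$, with $\xi$ small and in the subalgebra $\fa\oplus\bigoplus_{\alpha(v)\le0}\fg_\alpha$. The iterates of $a$ are equicontinuous on this set. So $a|_Y$ is entropy-expansive, and $\mu\mapsto h_\mu(a)$ is upper semicontinuous on the space of $a$-invariant probability measures on $Y$ \cite{Bo72,Mi76}. This function is also affine, and therefore commutes with taking barycenters.

Let $\mu_0$ be such a measure, and let $\mu_T$ be the average of $(\exp w)_*\mu_0$ over $w\in\mathcal C$ of norm at most $T$. Since $\exp w$ commutes with $a$, we have $h_{\mu_T}(a)=h_{\mu_0}(a)$. Any limit $\mu$ of $\mu_T$ as $T\to\infty$ is an $A$-invariant probability measure on $Y$ with $h_\mu(a)\ge h_{\mu_0}(a)$. Now pass to $A$-ergodic components and apply the variational principle.
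\end{proof}

\subsection{Step 2: The roots which carry entropy}

Let $U_\alpha=\exp\fg_\alpha$. We use the following result of Einsiedler and Katok \cite{EK03}; see also \cite[Sections 7 and 9]{EL10}.

\begin{theorem}[Entropy formula and high entropy theorem]\label{T:EK}
Let $\mu$ be an $A$-invariant and $A$-ergodic probability measure on $X$. There are numbers $s_\alpha\in[0,1]$, $\alpha\in\Phi$, such that:
\begin{enumerate}
\item[\rm(1)] $h_\mu(\exp v)=\sum_{\alpha\in\Phi}s_\alpha\,\alpha(v)^+$ for all $v\in\fa$;
\item[\rm(2)] if $s_\alpha>0$, $s_\beta>0$ and $\alpha+\beta\in\Phi$, then $\mu$ is $U_{\alpha+\beta}$-invariant and $s_{\alpha+\beta}=1$.
\end{enumerate}
\end{theorem}

Put $\Psi_\mu:=\{\alpha:s_\alpha>0\}$, so that
\begin{equation}\label{eq:entropy}
h_\mu(\exp v)\le\sum_{\alpha\in\Psi_\mu}\alpha(v)^+.
\end{equation}
Recall that $\Psi\subseteq\Phi$ is \emph{closed} if $(\Psi+\Psi)\cap\Phi\subseteq\Psi$, and \emph{symmetric} if $\Psi=-\Psi$. A closed symmetric set is itself a root system.

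\begin{lemma}\label{L:closed}
The set $\Psi_\mu$ is closed and symmetric. If $\gamma$ belongs to an irreducible component of $\Psi_\mu$ of rank at least two, then $\mu$ is $U_\gamma$-invariant.
\end{lemma}

\begin{proof}
Closedness is Theorem \ref{T:EK}(2). It follows that a root $\gamma=\alpha_1+\dots+\alpha_j$ with all $\alpha_i\in\Psi_\mu$ lies in $\Psi_\mu$. Indeed, $(\gamma,\alpha_i)>0$ for some $i$, so $\gamma-\alpha_i$ is zero or a root, and we can use induction on $j$.

The identity $h_\mu(a)=h_\mu(a^{-1})$ gives $\sum s_\alpha\alpha=0$. Since the roots lie in a lattice, there is also a relation $\sum_{\alpha\in\Psi_\mu}n_\alpha\alpha=0$ with positive integers $n_\alpha$. So for each $\beta\in\Psi_\mu$ the root $-\beta$ is a sum of elements of $\Psi_\mu$. This proves symmetry.

Finally, if $\gamma$ lies in a component of rank at least two, there is $\delta\in\Psi_\mu\smallsetminus\{\gamma\}$ with $(\gamma,\delta)>0$. Then $\gamma-\delta\in\Psi_\mu$, and Theorem \ref{T:EK}(2) applies to $\gamma=(\gamma-\delta)+\delta$.
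\end{proof}

For measures of compact support, arithmetic restricts $\Psi_\mu$ further. Put $l:=d$ in case (1) of Theorem \ref{T:forms} and $l:=d/p$ in case (2). In both cases $l\ge2$.

\begin{lemma}\label{L:arith}
Let $\mu$ be an $A$-invariant and $A$-ergodic probability measure whose support is compact and different from $X$.
\begin{enumerate}
\item[\rm(1)] In the setting of Theorem \ref{T:split}, all irreducible components of $\Psi_\mu$ have rank one.
\item[\rm(2)] In the setting of Theorem \ref{T:forms}(1) or (2), all irreducible components of $\Psi_\mu$ have rank at most $l-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{A:a}.
\end{proof}

\subsection{Step 3: The upper bounds}\label{S:upper}

If $X$ is noncompact, then $B(A)$ is the union of the sets $\{x:Ax\subseteq K\}$ over a compact exhaustion of $X$. If $X$ is compact, then $ND(A)$ is the union of the sets $\{x:Ax\cap O=\varnothing\}$ over a countable base of nonempty open sets $O$. So it suffices to bound $\dim Y$ for a compact $A$-invariant set $Y\ne X$. By Theorem \ref{T:ineq}, Lemma \ref{L:average} and \eqref{eq:entropy}, we only need to choose $V$ and the weights $\lambda_v$, and to bound $\sum_{\alpha\in\Psi}\alpha(v)^+$. Here $\Psi=\Psi_\mu$ for an $A$-ergodic measure $\mu$ on $Y$.

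We use the standard coordinates $t_i$ on $\fa$, with dual basis $e_i$. Note that if all components of a closed symmetric set $\Psi$ have rank one, then any two non-proportional roots in $\Psi$ are orthogonal and their sum is not a root.

\smallskip
\emph{The group $\Sp_{2m}$.} The roots are $\pm2t_i$ and $\pm t_i\pm t_j$. Take $V=\{\pm e_1,\dots,\pm e_m\}$ and $\lambda_v=\frac12$. Then \eqref{eq:weights} holds with equality for all roots. Two non-proportional roots involving $t_i$ are either non-orthogonal, or equal to $t_i+t_j$ and $t_i-t_j$ up to signs, in which case their sum is a root. By Lemma \ref{L:arith}(1), $\Psi$ contains at most one pair $\pm\alpha$ involving $t_i$. Hence
\begin{equation}\label{eq:sp}
h_\mu(\exp(\pm e_i))\le2
\end{equation}
for every compactly supported $A$-ergodic measure $\mu$, and
$$
\dim Y\le m+2m\cdot\tfrac12\cdot2=3m.
$$

\smallskip
\emph{The groups $\SO_{m,m}$ and $\SO_{m+1,m}$.} The roots are $\pm t_i\pm t_j$, together with $\pm t_i$ in the second case. Take for $V$ the $2^m$ vectors $\pm e_1\pm\dots\pm e_m$, and put $\lambda_v=2^{1-m}$. A long root equals $2$ on a quarter of $V$, and a short root equals $1$ on half of $V$. So \eqref{eq:weights} holds, and
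\begin{equation}\label{eq:so}
\dim Y\le m+2\max_{v\in V}\htop(\exp v|_Y).
\end{equation}
For $v\in V$, the four roots $\pm t_i\pm t_j$ together contribute $2$ to $\sum_{\alpha\in\Phi}\alpha(v)^+$, and the two roots $\pm t_i$ contribute $1$.

In the setting of Theorem \ref{T:split}, Lemma \ref{L:arith}(1) shows that the index sets $\{i,j\}$ and $\{i\}$ of the roots in $\Psi$ are pairwise equal or disjoint. Thus $\sum_{\alpha\in\Psi}\alpha(v)^+$ is at most $m$ for $\SO_{m+1,m}$, and at most $2\lfloor m/2\rfloor$ for $\SO_{m,m}$. By \eqref{eq:so}, $\dim Y$ is at most $3m$ and $m+4\lfloor m/2\rfloor$ respectively. These are the required bounds.

In the setting of Theorem \ref{T:forms}(3) we have $\Psi\neq\Phi$. Otherwise $\mu$ would be $G$-invariant by Lemma \ref{L:closed}, and $Y$ would equal $X$. Let $I=\{i:t_i\in\Psi\}$. Since $\Psi$ is closed and symmetric, $|I|<m$, and $\Psi$ contains no root $\pm t_i\pm t_j$ with $i\in I$ and $j\notin I$. Therefore
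$$
\sum_{\alpha\in\Psi}\alpha(v)^+\le m^2-(m-|I|)-2|I|(m-|I|)\le m^2-m,
$$
and \eqref{eq:so} gives $\dim Y\le2m^2-m$.

\smallskip
\emph{Forms of $\SL_n$.} Here $n=kd$, with $k=1$ in Theorem \ref{T:forms}(2), and the roots are $t_i-t_j$. Take the $n$ vectors $v_i=e_i-\frac1n\sum_je_j$, each with weight $1$. Then \eqref{eq:weights} holds. The set $\Psi$ consists of the roots $t_i-t_j$ with $i,j$ in a common block of some partition of $\{1,\dots,n\}$. By Lemma \ref{L:arith}(2) the blocks have size at most $l$. So $\sum_{\alpha\in\Psi}\alpha(v_i)^+\le l-1$, and
$$
\dim Y\le(n-1)+n(l-1)=nl-1.
$$
This equals $kd^2-1$ in case (1) and $d^2/p-1$ in case (2).

\subsection{Step 4: The lower bounds}

Except in Theorem \ref{T:forms}(3), our groups have the form $G=\bG(\RR)^\circ$ for a $\QQ$-group $\bG$, and $\Gamma$ is arithmetic.

\begin{lemma}\label{L:lower}
Let $\bL\subsetneq\bG$ be a connected reductive $\QQ$-subgroup of maximal rank which is split over $\RR$. Suppose that $\bL$ is an almost direct product over $\QQ$ of a $\QQ$-anisotropic group and of groups $\QQ$-isogenous to $\SL_2$. Then $\dim\big(B(A)\cap ND(A)\big)\ge\dim\bL$.
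\end{lemma}

\begin{proof}
Put $L=\bL(\RR)^\circ$, and choose $g\in G$ with $A':=g^{-1}Ag\subseteq L$. The group $A'$ is a product of split Cartan subgroups of the factors of $L$. The anisotropic factor has compact arithmetic quotient. In the arithmetic quotient of each other factor, the points with bounded orbit form a set of dimension $3$ \cite{Da86,KM96}. Hausdorff dimension is superadditive under products, so the set of $h\in L$ for which $A'h\Gamma$ is bounded has dimension $\dim\bL$. For such $h$, the $A$-orbit of $gh\Gamma$ is bounded. It is not dense, since it lies in the proper closed set $gL\Gamma/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:split}]
The upper bounds were proved in Step 3. For the lower bounds we apply Lemma \ref{L:lower}. In $\Sp_{2m}$ take $\bL=\SL_2^m$. For the orthogonal groups, recall that $\SO_{2,2}$ and $\SO_{2,1}$ are $\QQ$-isogenous to $\SL_2\times\SL_2$ and $\SL_2$. If $m$ is even, take $\bL=\SO_{2,2}^{m/2}$ in both $\SO_{m,m}$ and $\SO_{m+1,m}$. If $m$ is odd, take $\bL=\SO_{2,2}^{(m-1)/2}\times\SO_{2,1}$ in $\SO_{m+1,m}$. Each of these groups has dimension $3m$.

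It remains to treat $\SO_{m,m}$ for odd $m\ge5$. Consider the diagonal forms
$$
q_1=\langle7,1,-3,-3\rangle,\qquad q_2=\langle-1,-1,3,3\rangle,\qquad q_3=\langle1,-7\rangle,
$$
of signatures $(2,2)$, $(2,2)$ and $(1,1)$. The first two are anisotropic over $\QQ_3$, and the third is anisotropic over $\QQ$. Their coefficients cancel in pairs, so their orthogonal sum is a sum of five hyperbolic planes. Hence
$$
\bL=\SO(q_1)\times\SO(q_2)\times\SO(q_3)\times\SO_{2,2}^{(m-5)/2}
$$
embeds in $\SO_{m,m}$ over $\QQ$. It satisfies the hypotheses of Lemma \ref{L:lower}, and its dimension is $13+3(m-5)=3m-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:forms}]
Again only the lower bounds remain. We use standard facts on central simple algebras, for which see \cite{Pi82}. The totally real fields with prescribed local behavior that we need exist by weak approximation.

(1) Let $K\subset M_k(\QQ)$ be a totally real field of degree $k$ in which all primes ramified in $D$ split completely. The centralizer of $K$ in $M_k(D)$ is $D\otimes K$, which is a division algebra. So the centralizer $\bL$ of $K$ in $\bG$ is anisotropic. It has maximal rank, is split over $\RR$, and has dimension $kd^2-1$. Now apply Lemma \ref{L:lower}.

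(2) Let $K$ be a totally real field of degree $p$ in which all primes ramified in $D$ are inert. Then $D\otimes K$ has index $d/p$, so $K$ embeds in $D$. Apply Lemma \ref{L:lower} to its centralizer in $\bG$, which has dimension $p(d/p)^2-1$.

(3) By Margulis' arithmeticity theorem \cite{Ma91}, we may assume that $\Gamma$ is commensurable with the group of integer points of $\SO(q)$. Here $q$ is an anisotropic quadratic form over a totally real field $F$, of signature $(m+1,m)$ at one real place and definite at the others. Choose $w\in F^{2m+1}$ such that $q(w)>0$ at the first place. The connected stabilizer $L$ of $w$ is isomorphic to $\SO_{m,m}(\RR)^\circ$, and it meets $\Gamma$ in a cocompact lattice. Choose $g\in G$ with $g^{-1}Ag\subseteq L$. Then $gL\Gamma/\Gamma$ is a proper compact $A$-invariant submanifold of dimension $2m^2-m$.
\end{proof}

\section{A cone argument: Proof of Corollary \ref{C:sym}}\label{S:cone}

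If $S$ is diagonal with badly approximable diagonal entries, then $c(S)>0$. Such matrices form a set of dimension $m$, which gives the lower bound.

For the upper bound let $X=\Sp_{2m}(\RR)/\Sp_{2m}(\ZZ)$. It embeds properly in the space of unimodular lattices in $\RR^{2m}$. Put
$$
u_S=\begin{pmatrix}I&S\\0&I\end{pmatrix},\qquad
a_t=\mathrm{diag}(e^{t_1},\dots,e^{t_m},e^{-t_1},\dots,e^{-t_m}),
$$
and let $\mathcal C=\{t:t_i\ge0\text{ for all }i\}$.

Suppose that $t\in\mathcal C$ and that $a_tu_S\ZZ^{2m}$ contains a nonzero vector of supremum norm $\varepsilon<1$. Its coordinates are $e^{t_i}(Sq+p)_i$ and $e^{-t_i}q_i$ for some $p,q\in\ZZ^m$, and $q\ne0$ because $\varepsilon<1$. For each $i$ we have $\max(1,|q_i|)\le e^{t_i}$ and $\|(Sq)_i\|\le\varepsilon e^{-t_i}$. Thus $c(S)\le\varepsilon$. By Mahler's criterion, $c(S)>0$ therefore implies that $u_S\Gamma$ lies in one of the compact sets
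$$
Y_j:=\{x\in X:a_tx\in K_j\text{ for all }t\in\mathcal C\},
$$
where $(K_j)$ is a compact exhaustion of $X$.

By Lemma \ref{L:average} and \eqref{eq:sp}, we have $\htop(\exp e_i|_{Y_j})\le2$ for all $i$. Apply Proposition \ref{P:ineq} to $U=\{u_S\}$, for which $\fu_0=0$ and $\Delta=\{t_i+t_{i'}:i\le i'\}$. Take $V=\{e_1,\dots,e_m\}$ and $\lambda_v=\frac12$, so that \eqref{eq:weights} holds. We obtain $\dim\{S:u_S\Gamma\in Y_j\}\le m$ for every $j$. \qed

\appendix
\section{Proof of Lemma \ref{L:arith}}\label{A:a}

Suppose that $\Psi_\mu$ has an irreducible component $\Psi'$ of rank at least two. Let $H$ be the subgroup generated by the $U_\alpha$ with $\alpha\in\Psi'$. It is normalized by $A$, and it preserves $\mu$ by Lemma \ref{L:closed}. We first enclose $H$ in an anisotropic group normalized by $A$, using a recurrence argument in the spirit of \cite{Mo95,MT96}.

\begin{lemma}\label{L:hull}
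There are $g\in G$ and a connected semisimple $\QQ$-anisotropic subgroup $\bL\subseteq\bG$ such that $L:=g\bL(\RR)^\circ g^{-1}$ contains $H$, is normalized by $A$, and satisfies $Lg\Gamma\subseteq\supp\mu$.
\end{lemma}

\begin{proof}
For $x=g\Gamma$, let $\bL_g$ be the smallest $\QQ$-subgroup of $\bG$ containing $g^{-1}Hg$. By Ratner's theorem \cite{Ra91}, in the form given by Shah \cite{Sh91}, we have $\overline{Hx}=L_xx$ with $L_x=g\bL_g(\RR)^\circ g^{-1}$. The map $x\mapsto\fl_x:=\mathrm{Lie}(L_x)$ is Borel, because there are only countably many connected $\QQ$-subgroups. It satisfies $\fl_{ax}=\Ad(a)\fl_x$ for $a\in A$. So the image of $\mu$ is an $A$-invariant probability measure on the space of subspaces of $\fg$. On that space every forward orbit of an element of $A$ converges. By Poincar\'e recurrence the image measure is supported on fixed points.

Hence we can choose $x=g\Gamma\in\supp\mu$ such that $A$ normalizes $L:=L_x$. Put $\bL=\bL_g$. The orbit $Lx$ is contained in $\supp\mu$, and so it is compact.

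Suppose that the unipotent radical of $\bL$ is nontrivial. It is defined over $\QQ$, so the corresponding subgroup $N\subseteq L$ contains an element $\gamma\ne1$ which fixes $x$. The group $N$ is unipotent and normalized by $A$, so its roots lie in an open half-space. Thus $a^n\gamma a^{-n}\to1$ for some $a\in A$. These elements fix the points $a^nx$ of the compact set $\supp\mu$, which is impossible.

Therefore $\bL$ is reductive. Since $H$ is perfect, minimality shows that $\bL$ is semisimple. It is anisotropic by Godement's compactness criterion \cite{PR94}.
\end{proof}

The Lie algebra of $L$ is semisimple and normalized by $\fa$. So it is generated by the root spaces of a closed symmetric set $\Theta\subseteq\Phi$. The absolutely almost simple factors of $\bL$ correspond to the irreducible components of $\Theta$, and all of them are defined and split over $\RR$.

Let $\Theta'$ be the component containing $\Psi'$, let $\bH$ be the corresponding factor, and let $K$ be its field of definition. The Galois conjugates of $\bH$ are again factors of $\bL$. Consequently $K$ is totally real, and $\bH$ is split at every real place of $K$. Moreover $\bH$ is $K$-anisotropic, because $\mathrm{Res}_{K/\QQ}\bH$ is isogenous to a factor of $\bL$.

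\begin{proof}[Proof of Lemma \ref{L:arith}(1)]
We show that $\bH$ is $K$-isotropic, which is a contradiction. Up to permutations and sign changes of the coordinates, an irreducible closed subsystem of rank at least two in $B_m$, $C_m$ or $D_m$ is one of the following:
\begin{itemize}
\item the standard $B_j$ or $C_j$ with $j\ge2$, or the standard $D_j$ with $j\ge3$;
\item the system $\{t_i-t_{i'}:i\ne i',\ i,i'\le j\}$ with $j\ge3$.
\end{itemize}
Let $W$ be the subspace of the standard representation of $\bG$ spanned by the images of the elements of $\mathrm{Lie}(\bH)$. It is defined over $K$, and the invariant bilinear form is nondegenerate on it.

In the first case $\bH$ is $\Sp(W)$ or $\SO(W)$. A symplectic group is split. In the orthogonal case $\dim W\ge5$, and the form on $W$ is indefinite at every real place of $K$. By the Hasse--Minkowski theorem it is isotropic.

In the second case, over $\overline\QQ$ the space $W$ is the sum of the standard representation of $\SL_j$ and its dual. These are totally isotropic, and they are not isomorphic since $j\ge3$. So the commutant $E$ of $\bH$ in $\mathrm{End}_K(W)$ is a quadratic \'etale $K$-algebra, on which the adjoint involution acts nontrivially. Thus $\bH=\mathrm{SU}(W,f)$ for a Hermitian form $f$ of rank $j$ over $E$. (In the symplectic case we first multiply the resulting skew-Hermitian form by an invertible element of trace zero.)

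Since $\bH$ is split at each real place of $K$ and $j\ge3$, each real place splits in $E$. Hence the quadratic form $f(w,w)$, which has $2j\ge6$ variables over $K$, is indefinite at all real places. It is therefore isotropic. If $E$ is a field, it follows that $\bH$ is isotropic. If $E=K\times K$, then $\bH\cong\SL_j$ is split.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:arith}(2)]
Since $l\ge2$, components of rank one need no argument. Let $\Theta'$ have type $A_{j-1}$. It suffices to show that $j\le l$.

Put $\mathcal A=M_k(D)$. Let $R\subseteq\mathcal A$ be the $\QQ$-algebra generated, without adjoining $1$, by the Lie algebra of the $\QQ$-almost simple factor of $\bL$ containing $\bH$. Then $R\otimes\RR$ is conjugate to a sum of $[K:\QQ]$ diagonal blocks $M_j(\RR)$ in $M_{kd}(\RR)$, and the Galois group permutes the simple factors of $R\otimes\overline\QQ$ transitively. So $R$ is a central simple $K$-algebra of degree $j$, and $\bH=\SL_1(R)$. As $\bH$ is anisotropic, $R$ is a division algebra.

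Let $e$ be the identity element of $R$. The algebra $e\mathcal Ae$ is central simple over $\QQ$ and Brauer equivalent to $D$. The block description shows that $R$ is the centralizer of $K$ in $e\mathcal Ae$. Hence $R$ is Brauer equivalent to $D\otimes K$, and its index $j$ divides $d$. This settles the case $k\ge2$.

If $k=1$ and $j=d$, then $L=G$, and Lemma \ref{L:hull} gives $\supp\mu=X$, contrary to the hypothesis. So for $k=1$ we have $j\le d/p$.
\end{proof}

\end{document}
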